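# Sign changes of successive derivatives and analyticity: the sharp thresholds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N_n$ be the number of sign changes of the $n$-th derivative of a smooth function on an interval. Bernstein proved that the function is analytic if $N_n=0$ for all $n$, and Schaeffer extended this to bounded $N_n$. We prove that $\limsup N_n/n<1$ suffices, and that no bound of the form $N_n\le n-o(n)$ does. We also determine what happens at the threshold. The bound $N_n\le n-n^\alpha$ forces Gevrey regularity of index $1/\alpha$, and the bound $N_n\le n-\omega(n)$ forces quasianalyticity exactly when $\sum\omega(n)/n^2=\infty$. In each case bell-shaped functions show that the result is sharp.

## 1. Introduction

Throughout, $I$ is an open interval and $f\in C^\infty(I)$ is real-valued. We write $N_n=N_n(f,I)$ for the number of sign changes of $f^{(n)}$ in $I$. How does the growth of $N_n$ govern the analytic character of $f$? This classical question is one of the subjects of Pólya's survey [P].

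### Previous results

* Bernstein [B] proved that $f$ is real analytic if $N_n=0$ for all $n$. Schaeffer [Sc] proved the same when $N_n$ is bounded.
* For periodic $f$, with sign changes counted in a period, Pólya and Wiener [PW] proved that $f$ is entire if $N_n=o(\sqrt n)$. Szegő [Sz] weakened the hypothesis to $N_n<n/\log n$. For eigenfunction expansions, see [PS] and its references.
* Hirschman [H] proved Schoenberg's conjecture that no compactly supported function has $N_n=n$ for all $n$. Kodama, Masuda and Mitsumatsu [KMM] showed that $N_n\to\infty$ near a nontrivial zero of infinite order.
* A function $f\ge0$ that tends to zero at $\pm\infty$ and has $N_n(f,\mathbb R)=n$ for all $n$ is called *bell-shaped*. Building on [K], Kwaśnicki and Simon [KS] classified these functions. They need not be analytic, as $x^{-3/2}e^{-1/x}\mathbf 1_{x>0}$ shows.

The methods for periodic and bell-shaped functions are global. To my knowledge, Schaeffer's condition $N_n=O(1)$ has remained the weakest growth condition known to imply analyticity on an interval.

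### New results

The true threshold is the bell-shaped rate $N_n=n$, and regularity is governed by the deficit $n-N_n$.

**Theorem 1.** *Let $f\in C^\infty(I)$.*

1. *If $\theta=\limsup N_n/n<1$, then $f$ is real analytic. Its radius of convergence at $x$ is at least $c(1-\theta)\operatorname{dist}(x,\partial I)$, where $c>0$ is absolute.*
2. *If $N_n\le n-\varepsilon n^\alpha$ for all large $n$, where $\varepsilon>0$ and $0<\alpha<1$, then $f$ is of Gevrey class $1/\alpha$. That is, $|f^{(m)}|\le C_J^{m+1}(m!)^{1/\alpha}$ on each compact $J\subset I$.*
3. *Let $\omega\ge0$ be nondecreasing, with $\sum\omega(n)/n^2=\infty$. If two functions each satisfy $N_n\le n-\omega(n)$ for all large $n$ and have the same Taylor series at one point, then they coincide.*

**Theorem 2 (sharpness).** *Let $I$ be bounded, and let $\omega\ge0$ be nondecreasing with $\omega(n)=o(n)$. Among the bell-shaped functions with $N_n(f,I)\le n-\omega(n)$ for all large $n$:*

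1. *there is one that is not analytic on $I$;*
2. *if $\omega(n)=\varepsilon n^\alpha$ with $\varepsilon>0$ and $0<\alpha<1$, there is one that belongs to no Gevrey class of index less than $1/\alpha$ on $I$;*
3. *if $\sum\omega(n)/n^2<\infty$, there is one that vanishes on the left half of $I$ but not on all of $I$.*

Theorem 1 follows from an inequality. It says that a function whose $n$-th derivative falls short of $n$ sign changes obeys the same interior estimates as a polynomial of degree $n$, for derivatives of order less than the deficit.

**Theorem 3.** *There is an absolute constant $C$ with the following property. Let $f\in C^\infty(-1,1)$ be bounded and let $1\le m<n$. If $N_k\le k$ for all $k>m$, and $N_n<n-m$, then*
$$|f^{(m)}(0)|\le (Cn)^m\sup|f|.$$

For sublinear growth we find the exact domain of holomorphy. This contains the results of Bernstein, Schaeffer, Pólya–Wiener and Szegő quoted above.

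**Theorem 4.** *Suppose that $N_n(f,J)=o(n)$ for every compact interval $J\subset I$. Then $f$ extends holomorphically to the open disc with diameter $I$, understood as a half-plane or the plane if $I$ is unbounded.*

The disc cannot be enlarged: $\sum_{k\ge1}x^{2^k}$ has $N_n\le1$ on $(-1,1)$, and the unit circle is its natural boundary.

Finally, we obtain the sharp form of Schoenberg's conjecture. Call $x$ a *flat point* if $f$ and all its derivatives vanish at $x$, but $f$ is not identically zero in any neighbourhood of $x$.

**Theorem 5.** *If $f$ has $p$ distinct flat points in $I$, then $\liminf N_n/n\ge p$. In particular, every nonzero $f\in C_c^\infty(\mathbb R)$ satisfies $\liminf N_n/n\ge2$. The constant $2$ is attained by $\exp(-1/(1-x^2))\mathbf 1_{|x|<1}$.*

### Method

We take two ideas from [H] and [KS]: multiply $f^{(k)}$ by the polynomial that vanishes at its sign changes, and work with the Cauchy transform. Section 2 localises this argument with a weight whose singularities lie on the imaginary axis. Section 3 deduces that a large value of $f^{(m)}(0)$ forces the sign changes of higher derivatives to cluster near $0$. This gives upper bounds for those derivatives on both sides of the cluster. Section 4 uses the bounds to show that Rolle's theorem gains one sign change at every step from $m$ to $n$, as it does for a bell-shaped function on the whole line.

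In Sections 2–4, the letters $A,C,C_0,C_1,\dots$ denote absolute constants. Only $C$ may change from line to line.

## 2. A local bound for the Cauchy transform

In Sections 2–4, unless stated otherwise, $I=(-1,1)$ and $|f|\le1$. For $z=x+iy$ with $y>0$, put
$$F(z)=\int_{-1}^1\frac{f(t)}{t-z}\,dt,\qquad F_k(z)=\frac{F^{(k)}(z)}{k!}=\int_{-1}^1\frac{f(t)}{(t-z)^{k+1}}\,dt .$$
For $k\ge1$,
$$|F_k(z)|\le\int_{\mathbb R}|t-z|^{-k-1}dt\le\pi y^{-k}.\tag{1}$$

Since $\pi^{-1}\operatorname{Im}F$ is the Poisson integral of $f$, we have $\operatorname{Im}F^{(j)}(x+iy)\to\pi f^{(j)}(x)$ as $y\downarrow0$, for $x\in I$. Let $k=j+\ell$ with $\ell\ge1$. Integrating $\ell$ times from $x+i\infty$ gives
$$\pi f^{(j)}(x)=\operatorname{Im}\left[\frac{(-i)^\ell k!}{(\ell-1)!}\int_0^\infty y^{\ell-1}F_k(x+iy)\,dy\right],\tag{2}$$
whenever the integral converges absolutely.

If $N=N_k$ is finite, choose a set $Z\subset I$ of $N$ points such that $Pf^{(k)}$ does not change sign, where
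$$P(t)=\prod_{a\in Z}(t-a).$$

**Lemma 1.** *Let $k\ge1$, $N_k\le k$ and $0<L\le1/4$. If $|z|\le L/2$ and $y=\operatorname{Im}z>0$, then*
$$|P(z)F_k(z)|\le162\,e^{AkL}\,\frac{|P(iL)|}{L^k}\,\frac Ly .$$

*Proof.* Put $M=|P(iL)|L^{1-k}$. Since $N\le k$, we have $M\ge L$, and
$$|P(\pm iv)|\le|P(iL)|(v/L)^k\qquad(v\ge L).\tag{3}$$

*The weight.* On $\Omega=\mathbb C\setminus\{iv:v\in\mathbb R,\ |v|\ge L\}$ define
$$w(\zeta)=\sqrt{\zeta^2+L^2},\qquad q(\zeta)=\frac{L^2e^{-\lambda w(\zeta)}}{(L+w(\zeta))^2},$$
using the principal square root. The parameter $\lambda>0$ is chosen below.

The inequality $|\zeta^2+L^2|\ge|\zeta|^2-L^2$ gives $\operatorname{Re}w\ge|\operatorname{Re}\zeta|$ and $|L+w|^2\ge L^2+|w|^2\ge|\zeta|^2$. Also $|w(z)|\le2L$. Hence
$$|q(\zeta)|\le L^2|\zeta|^{-2}e^{-\lambda|\operatorname{Re}\zeta|},\qquad |q(z)|\ge\tfrac19e^{-2\lambda L},\tag{4}$$
and $q>0$ on $\mathbb R$. We use the two test functions
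$$\psi_0=Pq,\qquad\psi_1(\zeta)=\frac{L}{\zeta-z}\,\psi_0(\zeta).$$
Both are bounded in modulus by $2|Pq|$ for $|\zeta|\ge L$.

Apply Cauchy's formula in $\Omega$. Large arcs contribute nothing in the limit, because $\psi_\sigma(\zeta)=O(|\zeta|^{k-2})$. For real $t$ we get
$$\frac{\psi_0^{(k)}(t)}{k!}=e_0(t),\qquad\frac{\psi_1^{(k)}(t)}{k!}=\frac{(-1)^kLP(z)q(z)}{(t-z)^{k+1}}+e_1(t).\tag{5}$$
Here $e_\sigma(t)$ is the integral of $(2\pi i)^{-1}\psi_\sigma(\zeta)(\zeta-t)^{-k-1}$ over both sides of both cuts. By (1), (3) and (4),
$$\int_{\mathbb R}|e_\sigma(t)|\,dt\le\frac4{2\pi}\int_L^\infty2|P(iv)|\,\frac{L^2}{v^2}\,\frac{\pi}{v^k}\,dv\le4M.\tag{6}$$

*The cutoff.* Choose $\chi\in C_c^\infty(I)$ with $0\le\chi\le1$, with $\chi=1$ on $[-\frac12,\frac12]$, and with $|\chi^{(r)}|\le(C_0k)^r$ for $r\le k$. For example, convolve $\mathbf 1_{[-3/4,3/4]}$ with $k$ copies of a standard mollifier of radius $1/(8k)$.

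For $\frac12\le|t|\le1$ and $r\le k$, Cauchy's estimate on the disc of radius $1/4$ about $t$ gives
$$|\psi_\sigma^{(r)}(t)|\le(4k)^r\cdot32\cdot3^kL^2e^{-\lambda/4}.$$
Take $\lambda=4k\log(3e(C_0+4))$. Leibniz's rule and $k^k\le e^kk!$ then give
$$\frac1{k!}\int_{-1}^1\big|((1-\chi)\psi_\sigma)^{(k)}\big|\le32L^2\le8M.\tag{7}$$

*Positivity.* Integrate by parts $k$ times and use (5)–(7). This gives
$$\frac1{k!}\Big|\int f^{(k)}\chi\psi_0\Big|\le12M,\qquad |LP(z)q(z)F_k(z)|\le\frac1{k!}\Big|\int f^{(k)}\chi\psi_1\Big|+12M.$$
The function $f^{(k)}\chi\psi_0$ does not change sign, so the first inequality bounds its $L^1$ norm. Since $|\psi_1|\le(L/y)|\psi_0|$ on $\mathbb R$,
$$|LP(z)q(z)F_k(z)|\le12M(L/y+1)\le18ML/y.$$
The lower bound in (4) completes the proof, with $A=2\lambda/k$. ∎

## 3. A large derivative forces the sign changes to cluster

For $N_k\le k$ define
$$E=E(k,L)=k-\sum_{a\in Z}\frac{L^2}{a^2+L^2}=(k-N_k)+\sum_{a\in Z}\frac{a^2}{a^2+L^2}.$$
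Thus $E$ is small compared with $k$ only if $f^{(k)}$ has nearly $k$ sign changes, most of them at distance much less than $L$ from $0$.

**Lemma 2.** *Let $1\le m<k$, $N_k\le k$ and $0<L\le1/4$. If $E\ge m+2$, then*
$$|f^{(m)}(0)|\le(C_1k/L)^m\big(1+ke^{AkL}2^{-E}\big).$$

*Proof.* For $0<y\le L$,
$$y\frac d{dy}\log|P(iy)|=\sum_{a\in Z}\frac{y^2}{a^2+y^2}\le k-E.$$
Hence $|P(iL)/P(iy)|\le(L/y)^{k-E}$, and Lemma 1 gives
$$y^k|F_k(iy)|\le162\,e^{AkL}(y/L)^{E-1}\qquad(0<y\le L/2).\tag{8}$$
In particular, (2) applies with $x=0$, $j=m$ and $\ell=k-m$.

Let $\rho$ be $0$ on $[0,L/4]$, be $1$ on $[L/2,\infty)$, and be affine in between. Split the integral in (2) using $1=(1-\rho)+\rho$. By (8) and $k!/(\ell-1)!\le k^{m+1}$, the part with $1-\rho$ contributes at most
$$Ck^{m+1}e^{AkL}2^{-E}(2/L)^m.$$

For the other part, put $\hat f(\xi)=\int_{-1}^1f(t)e^{-i\xi t}dt$, so that $F(z)=i\int_0^\infty\hat f(\xi)e^{i\xi z}d\xi$. Let $\Gamma$ be a random variable with density $u^{\ell-1}e^{-u}/(\ell-1)!$ on $(0,\infty)$. By Fubini's theorem, the part with $\rho$ has modulus
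$$\Big|\int_0^\infty\mu(\xi)\hat f(\xi)\,d\xi\Big|\le\|\hat\mu\|_{L^1(\mathbb R)},\qquad \mu(\xi)=\xi^m\,\mathbb E\rho(\Gamma/\xi)\,\mathbf 1_{\xi>0}.$$
Put $R=4k/L$. Since $\mathbb E\Gamma^{m+1}\le k^{m+1}$, Markov's inequality gives, for $\xi>0$,
$$|\mu(\xi)|+|\xi\mu'(\xi)|\le(m+3)\,\xi^m\,\mathbb P(\Gamma\ge L\xi/4)\le(m+3)\min(\xi^m,R^{m+1}/\xi).$$
So $\mu\in H^1(\mathbb R)$, with $\|\mu\|_2\le CmR^{m+1/2}$ and $\|\mu'\|_2\le CmR^{m-1/2}$. By the Cauchy–Schwarz inequality and Plancherel's theorem,
$$\|\hat\mu\|_1\le C(\|\mu\|_2\|\mu'\|_2)^{1/2}\le CmR^m.$$
Adding the two parts proves the lemma. ∎

We now turn clustering into a pointwise bound outside the cluster.

**Lemma 3.** *There are absolute constants $\beta_*\in(0,1/16]$, $C_2$ and $C_3$ with the following property. Let $1\le m\le j$ and $0<\beta\le\beta_*$, and suppose that $N_k\le k$ for all $k>m$. If $|f^{(m)}(0)|\ge(C_2j/\beta)^m$, then*
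$$|f^{(j)}(\pm\beta)|\le\frac{j!}{\beta^j}\exp\Big(C_3\,j\big((m/j)^{1/4}+\beta^{1/2}\big)\Big).$$

*Proof.* Let $B\ge1$ be a constant to be chosen. Put
$$\ell=\big\lceil B(m+\sqrt j+j\beta)\big\rceil,\qquad k=j+\ell\le5Bj,\qquad L=4\beta,\qquad C_2=5BC_1.$$
Then $|f^{(m)}(0)|>2(C_1k/L)^m$. By Lemma 2, either $E<m+2$ or $2^E<ke^{AkL}$. In both cases, with $C$ independent of $B$,
$$65E+2+kL\le C(m+\sqrt k+k\beta)\le C\ell\,(B^{-1}+B^{-1/2}+\beta_*).$$
Here we used $\sqrt k\le\sqrt j+\sqrt\ell$ and $\ell\ge B$. Fix $B$ large and $\beta_*$ small, so that
$$65E+2+kL\le\ell.\tag{9}$$

Let $z=\pm\beta+iy$ with $0<y\le\beta$. Then $|z|\le L/2$. Lemma 1 and $N_k\le k$ give
$$\beta^k|F_k(z)|\le162\,e^{A\ell}\,\frac{4\beta}y\prod_{a\in Z}Q_a,\qquad Q_a=\frac{\beta\,|iL-a|}{L\,|z-a|}.$$

First consider the zeros with $|a|\le\beta/2$. For these,
$$Q_a\le\frac{1+|a|/L}{1-|a|/\beta}\le e^{9|a|/L}.$$
They satisfy $\sum a^2/L^2\le2E$, and hence $\sum|a|/L\le\sqrt{2kE}\le\sqrt{k\ell}$.

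Each remaining zero contributes at least $1/65$ to $E$, so by (9) there are at most $\ell-2$ of them. For each, $|iL-a|\le|z-a|+3L/2$ gives $Q_a\le4\beta/y$. Consequently
$$|F_k(z)|\le162\,e^{A\ell+9\sqrt{k\ell}}\,\beta^{-k}(4\beta/y)^{\ell-1}\qquad(0<y\le\beta).$$

Insert this in (2), using (1) for $y>\beta$. Since
$$\frac{k!}{(\ell-1)!}=j!\,\ell\binom k\ell\le j!\,\ell\,(ek/\ell)^\ell\le j!\,e^{3\sqrt{k\ell}},$$
we obtain $|f^{(j)}(\pm\beta)|\le j!\,\beta^{-j}e^{C\sqrt{k\ell}}$. Finally, $k\ell\le Cj^2(\sqrt{m/j}+\beta)$. ∎

## 4. Proof of Theorem 3

The next lemma is a one-sided variant of the Abel–Gontcharoff expansion. It replaces the decay at infinity that is available for bell-shaped functions.

**Lemma 4.** *Let $h\in C^\infty[0,1)$ and $0<b_0\le\dots\le b_{p-1}<1$. Put $V_0=1$, and for $1\le i\le p$ let $V_i$ be the volume of*
$$\Delta_i=\{0\le t_1\le\dots\le t_i:\ t_r\le b_{r-1}\text{ for }1\le r\le i\}.$$
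*If $h(0)>\sum_{i<p}|h^{(i)}(b_i)|V_i$, then there are points $0=t_0\le t_1\le\dots\le t_p<1$ with $(-1)^ih^{(i)}(t_i)>0$ for $0\le i\le p$.*

*Proof.* Write $h_i=(-1)^ih^{(i)}$. Let $D_i\subset\Delta_i$ be the set where $h_r(t_r)>0$ for all $r\le i$. Put $J_0=h(0)$ and $J_i=\int_{D_i}h_i(t_i)\,dt_1\cdots dt_i$. For $0\le t\le b_i$,
$$h_i(t)=h_i(b_i)+\int_t^{b_i}h_{i+1}\le|h_i(b_i)|+\int_t^{b_i}\max(h_{i+1},0).$$
Integrating over $D_i$, or taking $t=0$ when $i=0$, gives $J_i\le|h_i(b_i)|V_i+J_{i+1}$. Hence $J_p>0$, so $D_p$ is nonempty. ∎

Now let $1\le m<n$, and suppose that $N_k\le k$ for all $k>m$. We show that $|f^{(m)}(0)|>(C_4n)^m$ implies $N_n\ge n-m$, for a sufficiently large $C_4$. We may assume $f^{(m)}(0)>0$. Put $p=n-m$.

**Step 1: the points $b_i$.** Fix $K\ge2$ with $2(K/48)^2\ge4C_3+1$. Put
$$s=n\max(K^4,e/\beta_*),\qquad b(u)=\frac us\exp\Big(K(u/s)^{1/4}-K(m/u)^{1/8}\Big).$$
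The function $b$ is increasing, and
$$e^{-K}u/s\le b(u)\le eu/s\le\beta_*\qquad(m\le u\le n).$$
For $0\le i<p$ put $b_i=b(\max(i,m))$, and write $j=m+i$. Then
$$j/b_i\le S:=2e^Ks,$$
and $S$ is an absolute multiple of $n$. So if $C_4$ is large enough, Lemma 3 applies to every pair $(j,b_i)$.

**Step 2: the sum in Lemma 4.** Write $V_i=w_ib_i^i/i!$. Here $w_0=1$, and $w_i$ is the probability that the order statistics of $i$ independent uniform points in $[0,b_i]$ lie in $\Delta_i$. Lemma 3 and $j!/i!\le j^m$ give
$$|f^{(m+i)}(\pm b_i)|\,V_i\le S^mw_i\exp\Big(C_3j\big((m/j)^{1/4}+b_i^{1/2}\big)\Big).\tag{10}$$
For $i<K^8m$ the exponent is at most $Cm$, so these terms have sum at most $(CS)^m$.

Let $i\ge K^8m$, and put $\eta=(m/i)^{1/8}+(i/s)^{1/4}$. Then $K\eta\le2$, and the exponent in (10) is at most $4C_3i\eta^2$. Both $2^{1/8}-1$ and $1-2^{-1/4}$ exceed $1/12$, so
$$\frac{b(i/2)}{b(i)}\le\frac12e^{-K\eta/12}\le\frac12-\frac{K\eta}{48}.$$
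The constraint with $r=\lfloor i/2\rfloor+1$ in the definition of $\Delta_i$ requires more than half of the $i$ points to lie in $[0,b(i/2)]$. Hoeffding's inequality for the binomial distribution therefore gives
$$w_i\le\exp\big(-2i(K\eta/48)^2\big).$$
By the choice of $K$, the right side of (10) is at most $S^me^{-i\eta^2}\le S^me^{-i^{3/4}}$. Summing, for either sign and for large enough $C_4$,
$$\sum_{i<p}|f^{(m+i)}(\pm b_i)|\,V_i\le(CS)^m<f^{(m)}(0).$$

**Step 3: counting sign changes.** Apply Lemma 4 to $f^{(m)}(t)$ and to $f^{(m)}(-t)$. We obtain points
$$-1<u_p\le\dots\le u_0=0=t_0\le\dots\le t_p<1$$
with
$$f^{(m+i)}(u_i)>0,\qquad(-1)^if^{(m+i)}(t_i)>0.$$

We claim that for each $i\le p$ there are points $u_i=a_0<a_1<\dots<a_i=t_i$ with $(-1)^rf^{(m+i)}(a_r)>0$ for all $r$. This is clear for $i=0$ and $i=1$. Suppose that it holds for some $1\le i<p$. By the mean value theorem, each interval $(a_{r-1},a_r)$ contains a point where $(-1)^rf^{(m+i+1)}>0$. Adjoining $u_{i+1}$ on the left and $t_{i+1}$ on the right proves the claim for $i+1$.

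Taking $i=p$ gives $N_n\ge n-m$. ∎

## 5. Proofs of Theorems 1 and 5

**Proof of Theorem 1.** Suppose that $N_n\le n-\omega(n)$ for large $n$, where $\omega\ge0$ is nondecreasing and unbounded. Define
$$\nu(m)=\min\{n\ge1:\omega(n)>m\}.\tag{11}$$
For large $m$, the hypotheses of Theorem 3 hold with $n=\nu(m)$ on every subinterval of $I$. After rescaling, whenever $[x-r,x+r]\subset I$,
$$|f^{(m)}(x)|\le\big(C\nu(m)/r\big)^m\max_{[x-r,x+r]}|f|.\tag{12}$$

For (1), take $\omega(n)=(1-\theta)n/2$. Then $\nu(m)\le4m/(1-\theta)$, and the assertion follows from (12) and Taylor's formula.

For (2), we have $\nu(m)=O(m^{1/\alpha})$, so (12) is the required Gevrey bound.

For (3), exactly $\lceil\omega(n)\rceil$ integers $m\ge0$ satisfy $\nu(m)\le n$. Hence
$$\sum_{m\ge0}\frac1{\nu(m)}=\sum_{n\ge1}\frac{\lceil\omega(n)\rceil}{n(n+1)},\tag{13}$$
which diverges. By (12), the difference $g$ of the two functions satisfies $|g^{(m)}|\le C_J^{m+1}\nu(m)^m$ on each compact interval $J\subset I$. The Denjoy–Carleman theorem [Hö, Theorem 1.3.8] says that, when $\nu$ is nondecreasing and $\sum1/\nu(m)=\infty$, such a function vanishes identically if it has a zero of infinite order. ∎

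**Proof of Theorem 5.** Choose disjoint intervals centred at the flat points, with compact closures in $I$. It suffices to prove $\liminf N_n/n\ge1$ on each of them. Normalise one of them to be $(-1,1)$, with $|f|\le1$.

Suppose that $N_k\le(1-\varepsilon)k$ for infinitely many $k$. For large such $k$, put $m=\lfloor\varepsilon k/2\rfloor$. Apply Lemma 2, with $L=1/4$, to $t\mapsto f(x+t/2)$, where $|x|\le1/2$. This is allowed because $E\ge\varepsilon k\ge m+2$. We get
$$|f^{(m)}(x)|\le C^kk^m\le(C_\varepsilon m)^m\qquad(|x|\le1/2).$$
Taylor's formula at the flat point gives $|f(x)|\le(eC_\varepsilon|x|)^m$ for arbitrarily large $m$. So $f$ vanishes near $0$, a contradiction.

A nonzero compactly supported function has flat points at the two extremes of its support, which gives the bound $2$.

Finally, let $f(z)=\exp(-1/(1-z^2))$. By induction, $f^{(n)}=R_n(z)(1-z^2)^{-2n}f$ for $n\ge1$, where $R_n\ne0$ is a polynomial of degree at most $3n-2$. The real function $y\mapsto f(iy)-1$ tends to zero at $\pm\infty$, together with all its derivatives. By Rolle's theorem, its $n$-th derivative has at least $n$ distinct real zeros. So $R_n$ has at least $n-1$ nonreal zeros, and $N_n\le2n-1$. ∎

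## 6. Proof of Theorem 2

We may take $I=(-\frac12,\frac12)$. If $\omega$ is bounded, replace it by $\max(\omega(n),\sqrt n)$. Put $s_l=\nu(l)$ for $l\ge1$, with $\nu$ as in (11). Then $s_l/l\to\infty$. Define probability densities by
$$\hat f_{\rm sym}(\xi)=\prod_{l\ge1}(1+\xi^2/s_l^2)^{-1},\qquad\hat f_+(\xi)=\prod_{l\ge1}(1+i\xi/s_l)^{-2}.$$
The second is used only in case (3), where $\sum1/s_l<\infty$ by (13).

Both are smooth Pólya frequency functions. We use two classical facts about such functions [HW]: they are bell-shaped, and convolution with one of them does not increase the number of sign changes of a bounded function.

### 6.1. Failure of regularity

We have
$$|f_{\rm sym}^{(2m)}(0)|=\frac1\pi\int_0^\infty\xi^{2m}\hat f_{\rm sym}(\xi)\,d\xi.$$
Since $s_l/l\to\infty$, we have $\log\hat f_{\rm sym}(\xi)=o(\xi)$. Thus $\int\cosh(\delta\xi)\hat f_{\rm sym}(\xi)\,d\xi=\infty$ for every $\delta>0$, and the Taylor series of $f_{\rm sym}$ at $0$ has radius of convergence zero.

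In case (2), $s_l\asymp l^{1/\alpha}$, so $\log\hat f_{\rm sym}(\xi)=O(\xi^\alpha)$. Integrating over $[m^{1/\alpha},m^{1/\alpha}+1]$ gives $|f^{(2m)}_{\rm sym}(0)|\ge e^{-O(m)}m^{2m/\alpha}$. This excludes every Gevrey index below $1/\alpha$.

In case (3), $f_+$ is the density of a convergent sum of independent exponential variables. It vanishes on $(-\infty,0]$, and its support contains $0$.

It remains to count sign changes. Fix a large $n$ and put $r=\lceil\omega(n)\rceil-1$. Then $s_r\le n$ and $r=o(n)$. We prove that both functions satisfy
$$N_n(f,I)\le n-2r+2.\tag{14}$$
The right side is at most $n-\omega(n)$ for large $n$, so this proves the theorem.

### 6.2. A positivity fact

Let $\Theta=y\,d/dy$. For large $n$ and every subset $T$ of $\{n-2r+1,\dots,n\}$,
$$\prod_{b\in T}(\Theta+b)\,e^{-y}>0\qquad(0\le y\le n/2).\tag{15}$$

For the full set, the left side is $(2r)!\,e^{-y}L^{(a)}_{2r}(y)$, where $L^{(a)}_{2r}$ is the Laguerre polynomial and $a=n-2r$. It is positive at $0$. Its zeros are the eigenvalues of the symmetric tridiagonal matrix with diagonal entries $2l+a+1$ for $0\le l<2r$ and off-diagonal entries $\sqrt{l(l+a)}$ for $1\le l<2r$. By Gershgorin's theorem, they are at least
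$$\min_{0\le l<2r}\tfrac12\Big[(\sqrt{l+a}-\sqrt l)^2+(\sqrt{l+1+a}-\sqrt{l+1})^2\Big]\ge(\sqrt n-\sqrt{2r})^2>n/2.$$
Removing a factor preserves positivity, because $v=(\Theta+b)u$ with $u$ smooth implies $u(y)=\int_0^1t^{b-1}v(ty)\,dt$. This proves (15).

### 6.3. The one-sided example

Write $f_+=g*h$, where $g$ contains the $2r$ exponential factors with $l\le r$. The function $h$ is a smooth Pólya frequency function supported in $[0,\infty)$. With $D=d/dx$, the distributional derivative of $g$ has the form
$$g^{(n)}=Q(D)\delta_0+\gamma,\qquad\deg Q\le n-2r,\tag{16}$$
where $\gamma$ is the ordinary $n$-th derivative away from $0$.

By partial fractions, for $x>0$ the value $g(x)$ is a fixed nonzero multiple of the divided difference of $s\mapsto e^{-sx}$ at the $2r$ rates. So $\gamma(x)$ is a nonzero multiple of $\partial_s^{2r-1}(s^ne^{-sx})$ at some $s\in(0,n]$. Apply (15) with $y=sx$ and $T=\{n-2r+2,\dots,n\}$. It shows that $\gamma$ has no zero in $(0,\frac12]$.

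On $I$ we have $f_+^{(n)}=h*\big(Q(D)\delta_0+\gamma\mathbf 1_{(0,1/2)}\big)$. Using finite differences, approximate $Q(D)\delta_0$ by step functions with $n-2r+1$ adjacent steps to the left of $0$. The expression in parentheses then becomes a bounded function with at most $n-2r+1$ sign changes. Neither convolution with $h$ nor passage to a pointwise limit increases this number. This proves (14) for $f_+$.

### 6.4. The symmetric example

Let $\mathcal P$ be the class of densities with Fourier transform $e^{-t\xi^2}\prod_{l=1}^M(1+a_l^2\xi^2)^{-1}$, where $t>0$, $M<\infty$ and $a_l\ge0$.

**Lemma 5.** *If $g\in\mathcal P$, then $g^{(n)}$ has exactly $n$ real zeros, all simple. Adding a factor $(1+a^2\xi^2)^{-1}$ to $\hat g$ does not increase the number of these zeros in $I$.*

*Proof.* Let $Q\ne0$ be a real polynomial. We first show that $Q(D)g$ has at most $\deg Q$ real zeros, counted with multiplicity. Rolle's theorem, applied to $e^{\pm x/a}v$, shows that $1\pm aD$ does not decrease the number of zeros of an analytic Schwartz function $v$. Moreover, $\prod(1-a_l^2D^2)Q(D)g$ is a Gaussian times a polynomial of degree $\deg Q$. The bound follows.

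On the other hand, the $n$-th derivative of a nonzero Schwartz function has at least $n$ sign changes. This proves the first assertion. By parity, $v=g^{(n)}$ has $\lfloor n/2\rfloor$ positive zeros. Its sign near $+\infty$ is $(-1)^n$, so its sign immediately to the right of $0$ is the same for all $g\in\mathcal P$.

We claim that $v'v''<0$ at every positive zero $x$ of $v$. Suppose first that $v''(x)=0$. For a suitable real $c$, the function $v''-cv=(g''-cg)^{(n)}$ then has multiple zeros at both $x$ and $-x$. It also has at least $n$ sign changes, and hence at least $n+4$ zeros with multiplicity. This contradicts the upper bound $n+2$. So $v'v''\ne0$ at the positive zeros, for every $g\in\mathcal P$.

Now deform all the $a_l$ to $0$. The positive zeros move continuously, so it is enough to check the sign for the Gaussian. There the claim follows from $2tv''=-xv'-(n+1)v$.

Finally, remove one factor from $\hat g$, with parameter $a>0$. The $n$-th derivative of the resulting density is $u=v-a^2v''$. At each positive zero of $v$, the claim shows that $u$ has the sign of $v'$. Also $u$ and $v$ have the same sign immediately to the right of $0$. So if $x_1<x_2<\cdots$ are the positive zeros of $v$, then $u$ vanishes in each of the intervals $(0,x_1),(x_1,x_2),\dots$. By parity, $u$ has at least as many zeros in $I$ as $v$. ∎

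Now let $\hat g(\xi)=\prod_{l\le r}(1+\xi^2/s_l^2)^{-1}$. Formula (16) holds for this $g$ too. For $x>0$, the value $g(x)$ is a fixed nonzero multiple of the divided difference of $\sigma\mapsto\sigma^{-1/2}e^{-x\sqrt\sigma}$ at $s_1^2,\dots,s_r^2$. Hence $\gamma(x)$ is a nonzero multiple of
$$\partial_\sigma^{r-1}\big(\sigma^{(n-1)/2}e^{-x\sqrt\sigma}\big)=\frac{\sigma^{(n-1)/2}}{(2\sigma)^{r-1}}\prod_{l=0}^{r-2}(\Theta+n-1-2l)\,e^{-y}\Big|_{y=x\sqrt\sigma}$$
at some $\sigma\in(0,n^2]$. By (15), $\gamma$ has no zero in $(0,\frac12]$.

The distribution $g^{(n)}$ annihilates polynomials of degree less than $n$. By (16), the odd function $x^{n-2r+1}\gamma(x)$ is therefore orthogonal to all polynomials of degree at most $2r-2$. So it has at least $2r-1$ sign changes. Consequently $\gamma$ has at least $r-1$ sign changes in $(\frac12,\infty)$, and as many in $(-\infty,-\frac12)$.

These sign changes persist when $g$ is convolved with a Gaussian of sufficiently small variance. The $n$-th derivative of that convolution thus has at most $n-2r+2$ zeros in $I$. By Lemma 5, this remains true after adding the factors with $r<l\le M$. Let $M\to\infty$, and then let the variance tend to zero. The $n$-th derivatives converge uniformly, by dominated convergence of the Fourier integrals. This proves (14) for $f_{\rm sym}$ and completes the proof of Theorem 2. ∎

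## 7. Proof of Theorem 4

By Theorem 1, $f$ is analytic on $I$. By exhaustion and an affine change of variable, it suffices to assume $[-1,1]\subset I$ and to extend $f$ to the unit disc.

For $c\ge0$, let $D_c$ be the open disc with centre $ic$ and radius $R=\sqrt{1+c^2}$. Let $\Lambda_c$ be the intersection of $D_c$ with its mirror image in $\mathbb R$. These lenses have vertices $\pm1$, and they increase to the unit disc as $c\downarrow0$. The function $f$ extends to $\Lambda_c$ for large $c$. Let $c$ be the infimum of the values for which it does. Then $f$ extends to $\Lambda_c$. We suppose that $c>0$ and derive a contradiction.

By Plemelj's formula, the Cauchy transform $F$ of $f|_{[-1,1]}$ continues from the upper half-plane to all of $D_c$, and $\operatorname{Im}F^{(n)}=\pi f^{(n)}$ on $(-1,1)$. Cauchy's estimates give, locally uniformly in $D_c$,
$$|F^{(n)}(z)|\le n!\,e^{nU(z)+o(n)},\qquad U(z)=-\log(R-|z-ic|).\tag{17}$$
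Fix $x\in(-1,1)$. We show that
$$\limsup_{n\to\infty}\frac1n\log\frac{|f^{(n)}(x)|}{n!}<U(x).\tag{18}$$

**An integral bound.** We have $U(x+\zeta)=U(x)+a\operatorname{Re}\zeta-b\operatorname{Im}\zeta+O(|\zeta|^2)$, where $a$ is real and $b>0$ because $c>0$. On the upper semicircle $|\zeta|=r$,
$$\operatorname{Im}\zeta\ge\frac{(\operatorname{Im}\zeta)^2}r=\frac{\operatorname{Re}(r^2-\zeta^2)}{2r}.$$
Fix $r$ so small that the closed disc of radius $r$ about $x$ lies in $\Lambda_c$ and the error term is at most $br/4$. Then $U(x+\zeta)\le\operatorname{Re}H(\zeta)$ on the semicircle, where
$$H(\zeta)=U(x)+a\zeta-\frac b{2r}(r^2-\zeta^2)+\frac{br}4.$$
This is a real polynomial with $H(0)<U(x)$.

Let $P_n$ be the monic polynomial attached to the sign changes of $f^{(n)}$ in $(-1,1)$. Its degree is $o(n)$, so $|P_n|\le e^{o(n)}$ in the unit disc. Integrate $(P_nF^{(n)})(x+\zeta)e^{-nH(\zeta)}$ around the upper half-disc, take imaginary parts, and use (17). Since $P_nf^{(n)}$ does not change sign,
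$$\int_{-r}^r|(P_nf^{(n)})(x+t)|\,e^{-nH(t)}\,dt\le n!\,e^{o(n)}.$$
Hence there are $\eta\in(0,r)$ and $\gamma>0$ such that, for large $n$, the functions
$$G_n(\zeta)=\frac1{n!}\int_0^\zeta(P_nf^{(n)})(x+t)\,dt$$
satisfy $|G_n|\le e^{n(U(x)-2\gamma)}$ on $[-\eta,\eta]$.

**A pointwise bound.** The functions $G_n$ are holomorphic and bounded by $e^{O(n)}$ in $|\zeta|\le\eta$. Apply the two-constants theorem in each half-disc. It gives $\delta>0$, independent of $n$, such that $|G_n|\le e^{n(U(x)-\gamma)}$ for $|\zeta|\le2\delta$. Thus $|G_n'|\le\delta^{-1}e^{n(U(x)-\gamma)}$ on $|\zeta|=\delta$.

The mean of $\log|P_n(x+\zeta)|$ on this circle is at least $(\deg P_n)\log\delta=o(n)$. The sub-mean value inequality for $\log|f^{(n)}|$ now gives (18).

**Conclusion.** By (18), the radius of convergence of $f$ at each $x\in(-1,1)$ exceeds $\operatorname{dist}(x,\partial D_c)$. Every point of the open lower arc of $\partial\Lambda_c$ is the point of $\partial D_c$ nearest to some such $x$. So $f$ continues across the lower arc, and by symmetry across the upper arc. It is also analytic at $\pm1$. Therefore $f$ extends to a neighbourhood of the compact convex set $\overline{\Lambda_c}$, and hence to $\Lambda_{c'}$ for some $c'<c$. This contradiction shows that $c=0$. ∎

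## 8. Concluding remarks

**The hypotheses of Theorem 3.** The inequality $N_n<n-m$ must be strict. Let $f$ be the convolution of $x_+^{m-1/2}$ with a Gaussian. Then $f^{(m)}$ is bell-shaped by [K], so $N_k\le k-m$ for all $k\ge m$. As the variance tends to zero, $f$ stays bounded on $(-1,1)$ while $f^{(m)}(0)\to\infty$.

The condition $N_k\le k$ cannot be dropped either. Let $T_{n-1}$ be the Chebyshev polynomial, and convolve $(T_{n-1}(1-2x)-1)\mathbf 1_{x>0}$ with a Gaussian. The $n$-th derivative is a Gaussian times a polynomial of degree at most $n-2$, so $N_n<n-1$. As the variance tends to zero, the supremum norm on $(-1,1)$ tends to $2$, while $|f'(0)|\to(n-1)^2$.

**The dependence on $\theta$.** For $f(x)=1/(x^2+h^2)$ on $(-1,1)$, the derivative $f^{(n)}$ is a multiple of $\operatorname{Im}(x-ih)^{-n-1}$. Hence $1-\theta=\frac2\pi\arctan h$, while the radius of convergence at $0$ is $h$. So the factor $1-\theta$ in Theorem 1 has the correct order as $\theta\to1$. I have not determined the exact domain of holomorphy for $0<\theta<1$.
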